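\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{ex}[theorem]{Example}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\E{\mathcal{E}}
\def\eps{\varepsilon}

\begin{document}

\title[Isometric cubes and flats in Hofer's metric]{Isometric Embeddings of Cubes and Flats into the group of Hamiltonian Diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every closed symplectic manifold $(M,\omega)$, the group $Ham(M,\omega)$ with Hofer's metric contains an isometric copy of the infinite-dimensional cube $[0,h]^\infty$, where $h$ is any number below half the Gromov width. This removes the monotonicity hypothesis and all metric distortion from a theorem of Stevenson. If the first Betti number of $M$ is positive, we embed the entire normed space $C_c^\infty((0,1))$ isometrically. In particular, every such manifold has infinite Hofer diameter. The proofs rest on an inequality between spectral invariants and boundary depth, and on a count of Betti numbers in cyclic covers.
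\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $(M,\omega)$ is a closed connected symplectic manifold of dimension $2n>0$. We write $\phi_F$ for the time-one map of the Hamiltonian flow of $F:\R/\Z\times M\to\R$. On the group $Ham(M,\omega)$ of all these maps, the \emph{Hofer norm} and \emph{Hofer's metric} are
\[
\|\phi\|_H=\inf_{\phi_F=\phi}\int_0^1\Big(\max_M F_t-\min_M F_t\Big)\,dt,
\qquad d_H(\phi,\psi)=\|\phi^{-1}\psi\|_H .
\]
Let $B(r)=\{z\in\C^n:\pi|z|^2\le r\}$. The \emph{Gromov width} $w$ of $M$ is the supremum of the $r$ for which $B(r)$ embeds symplectically in $M$. If $[\omega]=\lambda c_1(TM)$ on $\pi_2(M)$ for some $\lambda\in\R$, we call $M$ \emph{$\lambda$-monotone} and let $\gamma\geq0$ be the generator of $\omega(\pi_2(M))$. Finally, let $\E$ be the additive group $C_c^\infty((0,1))$ with the supremum norm $\|\cdot\|_\infty$. Our main theorem is the following.

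\begin{theorem}\label{main}
Let $M$ be any closed connected symplectic manifold, and let $h>0$ satisfy one of the following conditions:
\begin{enumerate}
\item[(a)] $h<w/2$;
\item[(b)] $M$ is $\lambda$-monotone with $\lambda\le0$, and $h<w$;
\item[(c)] $M$ is $\lambda$-monotone with $\lambda>0$, and $h<\min\{w,\gamma/2\}$.
\end{enumerate}
Then there is a homomorphism $\Phi:\E\to Ham(M,\omega)$ such that for all $f,g\in\E$,
\[
\min\{h,\|f-g\|_\infty\}\ \le\ d_H(\Phi(f),\Phi(g))\ \le\ \|f-g\|_\infty .
\]
\end{theorem}

Thus $\Phi$ is isometric on every subset of diameter at most $h$. For instance, let $[0,1]^\infty$ be the set of finitely supported sequences in $[0,1]$, and choose $f_1,f_2,\ldots\in\E$ of norm one with disjoint supports. Then $\Psi(x)=\Phi(h\sum_i x_if_i)$ satisfies
\begin{equation}\label{cube}
d_H(\Psi(x),\Psi(y))=h\,\|x-y\|_{\ell^\infty}\qquad\text{for all }x,y\in[0,1]^\infty .
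\end{equation}
It follows that every finite metric space of diameter at most $h$ embeds isometrically in $Ham(M,\omega)$.

Theorem \ref{main} strengthens the main theorem of Stevenson \cite{St}. He assumes that $M$ is $\lambda$-monotone and contains a ball $B(2\pi R)$, with $4\pi R\le\gamma$ unless $\gamma=0$. For each $\eps>0$ he then embeds $[0,1]^\infty$ so that Hofer distances lie between $2\pi R\|x-y\|_{\ell^\infty}-\eps$ and $4\pi R\|x-y\|_{\ell^\infty}$. Under his assumptions every $h<2\pi R$ satisfies (b) or (c), so the equality \eqref{cube} implies both of his inequalities. Case (b) drops the restriction involving $\gamma$ for negative monotone manifolds, and case (a) places no restriction on $M$ at all.

Under a purely topological hypothesis we can also remove the bound on the size of the cube.

\begin{theorem}\label{flat}
Suppose that $b_1(M)>0$. Then there is a homomorphism $\Phi:\E\to Ham(M,\omega)$ such that for all $f,g\in\E$,
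\[
d_H(\Phi(f),\Phi(g))=\|f-g\|_\infty .
\]
In particular, $Ham(M,\omega)$ has infinite Hofer diameter. More generally, this holds whenever $M$ contains a closed cooriented hypersurface whose preimage in some connected finite cover has a non-separating component.
\end{theorem}

The Hofer diameter is conjectured to be infinite for every closed symplectic manifold; see \cite[Problem 20]{MS}, and \cite{JK} for a recent account. Cases of this conjecture were proved in \cite{LM,Po,Sch,Os,EP03,Mc}, among other places. As for large flats, Py \cite{Py} found quasi-flats of every finite dimension when $M$ contains a $\pi_1$-injective Lagrangian of non-positive curvature. Usher \cite{U13} found infinite-dimensional ones when $M$ carries a non-trivial autonomous Hamiltonian flow without non-constant contractible closed orbits. After Stevenson's paper, the two-sphere was settled by Cristofaro-Gardiner, Humili\`ere and Seyfaddini \cite{CHS} and by Polterovich and Shelukhin \cite{PS}. The latter embed $\E$ isometrically in $Ham(S^2)$ and also treat certain products $S^2\times S^2$. Sun \cite{Sun} and Feng and Zhang \cite{FZ} obtain quasi-flats and flats from suitable incompressible Lagrangians. Most recently, Jo and Kang \cite{JK} embed $\E$ quasi-isometrically for a class of monotone manifolds which includes $\C P^n$ for $n\ge2$.

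Beyond dimension two, these results all require symplectic information about $M$, such as a Lagrangian submanifold, a special flow, or control of the holomorphic spheres. The hypothesis of Theorem \ref{flat} does not involve $\omega$. To our knowledge, even the infinitude of the diameter is new in this generality, and Theorem \ref{main} gives the first infinite-dimensional cube that exists for all closed symplectic manifolds. We do not settle the diameter conjecture for the manifolds outside Theorems \ref{flat} and \ref{heavy}.

\begin{ex}
Theorem \ref{flat} applies to every symplectic form on $N\times\Sigma_g$ with $g\ge1$, to every compact K\"ahler manifold with a non-zero holomorphic one-form, and to blow-ups of these of any size.

It also applies if $\pi_1(M)$ surjects onto a free product $G_1*G_2$ of non-trivial finite groups, even when $b_1(M)=0$. Realize the surjection by a map from $M$ to the space obtained by joining $BG_1$ to $BG_2$ with an arc, and let $\Sigma$ be a regular fiber over the arc. The $(G_1\times G_2)$-cover of $M$ maps $\pi_1$-surjectively to a complete bipartite graph containing a cycle. Some loop therefore has non-zero intersection number with a component of the preimage of $\Sigma$, and that component is non-separating.
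\end{ex}

We deduce Theorem \ref{flat} from the following criterion, which turns finitely many \emph{heavy} sets, in the sense of Entov and Polterovich \cite{EP09}, into an infinite-dimensional flat. Write $b(M)=\dim H^*(M;\Q)$.

\begin{theorem}\label{heavy}
Let $M'\to M$ be a connected finite cover, possibly trivial. Suppose that $M$ contains $b(M')+1$ pairwise disjoint compact sets whose preimages in $M'$ are heavy. Then the conclusion of Theorem \ref{flat} holds for $M$.
\end{theorem}

All of our diffeomorphisms are generated by Hamiltonians $g\circ u$, where $u:M\to[0,1]$ is fixed and $g$ oscillates. We bound their Hofer norms from below by the boundary depth, a strategy due to Usher \cite{U13} and followed in \cite{St}. The new step is Lemma \ref{max}, which bounds the boundary depth from below with no knowledge of the periodic orbits. It is derived from the acyclic square behind Varolgunes' Mayer--Vietoris theorem \cite{V}. For Theorem \ref{flat} we also show that the level sets of an essential circle-valued function become heavy in a cyclic cover. If they did not, the degree of the cover would divide its total Betti number, and this fails for large prime degrees. Here we use the characterization of heaviness by Mak, Sun and Varolgunes \cite{MSV}. Covering spaces were used earlier to estimate Hofer's metric in \cite{LM,Py}, and families of heavy hypersurfaces in \cite{FZ,JK}.

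Section \ref{HF} collects the results from Floer theory that we quote. Section \ref{BD} proves our lower bound for the boundary depth, and Section \ref{RS} verifies its hypothesis inside a Darboux ball. Theorem \ref{main} is proved in Section \ref{MP}, and Theorems \ref{flat} and \ref{heavy} in Section \ref{AD}.

\section{Hamiltonian Floer homology}\label{HF}

Nothing in this section is new. We use Floer theory of contractible orbits with rational coefficients, as set up in \cite{V} and \cite[Section 2]{MSV}. For general $M$, this theory rests on virtual techniques. Our sign conventions are the homological ones of \cite{St}, so a Hamiltonian $F$ here corresponds to $-F$ in \cite{V,MSV}, and our $c(a,F)$ is $-c(a;-F)$ in the notation of \cite{MSV}.

Let $\Lambda$ be the Novikov field of series $\sum_i q_iT^{s_i}$ with $q_i\in\Q$ and real exponents $s_i\to\infty$. Let $\nu$ be the valuation given by the lowest exponent, and let $\Lambda_0=\{\nu\ge0\}$. We extend $\nu$ in the same way to $QH=H^*(M;\Q)\otimes\Lambda$, a $\Lambda$-vector space of dimension $b(M)$.

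For non-degenerate $F$, the Floer complex is the free $\Lambda_0$-module on the contractible one-periodic orbits, and a trajectory of energy $E$ is counted with weight $T^E$. Denote its homology by $HF(F)$. The PSS isomorphism $HF(F)\otimes_{\Lambda_0}\Lambda\cong QH$ gives a map
\[
\iota_F:HF(F)\to QH
\]
whose kernel is the torsion submodule. For $F\ge G$ there is a continuation map $HF(F)\to HF(G)$, and its composition with $\iota_G$ is $\iota_F$. The \emph{spectral invariant} of $a\in QH\setminus\{0\}$ and the \emph{boundary depth} are
\[
c(a,F)=\inf\{s\in\R: T^sa\in\operatorname{im}\iota_F\},\qquad
\beta(F)=\min\{s\ge0: T^s\ker\iota_F=0\}.
\]
Equivalently, $\beta(F)$ is the length of the longest finite bar in the barcode of $F$; see \cite{UZ,KS}. Both quantities are Lipschitz in the $C^0$ norm of $F$, and so extend to degenerate Hamiltonians.

In the following list, $F$ and $G$ are autonomous. For (F1) and (F2), see \cite{Oh,FOOO,MSV}.

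\begin{enumerate}
\item[(F1)] We have $c(a,0)=-\nu(a)$, and $c(\kappa a,F)=c(a,F)-\nu(\kappa)$ for $\kappa\in\Lambda$. Moreover $c(a+a',F)\le\max\{c(a,F),c(a',F)\}$. Here $c(0,F)=-\infty$.

\item[(F2)] If $F\le G$, then $c(a,F)\le c(a,G)$. For $s\in\R$ and $\psi\in Ham(M,\omega)$, we have $c(a,F+s)=c(a,F)+s$ and $c(a,F\circ\psi)=c(a,F)$.

\item[(F3)] (Duality; \cite[Lemma 2.2]{EP03}, \cite[Section 2.1]{MSV}.) We have $c(1,F)=-\inf_a c(a,-F)$, where $a$ ranges over the classes for which $\langle a,[M]\rangle\in\Lambda$ has non-zero constant term.

\item[(F4)] (\cite{U10}, building on work of Oh.) If the flow of $F$ has no non-constant contractible closed orbit of period at most one, then $c(1,F)=\max F$.

\item[(F5)] (\cite{U13}.) We have $\beta(F)\le\|\phi_F\|_H$. In particular, $\beta(0)=0$.

\item[(F6)] (\cite{KS}.) If $M$ is $\lambda$-monotone with $\lambda>0$, then $\beta(F)\le c(1,F)+c(1,-F)$.
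\end{enumerate}

The next statement is the basic step in Varolgunes' proof of the Mayer--Vietoris property. He states it for two Hamiltonians together with their minimum and maximum. In our case the two Hamiltonians are $F+P$ and $F+Q$.

\begin{theorem}[{\cite[Section 4.1]{V}}]\label{square}
Let $F$ be a time-dependent Hamiltonian, and let $P,Q:M\to[0,\infty)$ be smooth functions with disjoint supports. Suppose that $F$, $F+P$, $F+Q$ and $F+P+Q$ are non-degenerate, and that none of them has a one-periodic orbit meeting both supports. Then
\[
HF(F+P+Q)\longrightarrow HF(F+P)\oplus HF(F+Q)\longrightarrow HF(F)
\]
is exact. The first arrow is the pair of continuation maps, and the second is their difference.
\end{theorem}

The reason is that the total complex of the square of continuation maps is acyclic. This can be checked modulo the maximal ideal of $\Lambda_0$, where only solutions of zero energy contribute and the square splits into one summand for each loop. A loop missing the support of $P$ gives a summand in which the two maps that remove $P$ are isomorphisms, and likewise for $Q$.

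Finally, a compact set $K\subset M$ is \emph{heavy} if $c(1,F)\ge\min_KF$ for all $F\in C^\infty(M)$. By \cite[Section 2.2]{MSV}, this agrees with heaviness for the unit as defined in \cite{EP09}. A compact set containing a heavy set is clearly heavy. We write $SH_M(K)$ for the relative symplectic cohomology of $K$ over the field $\Lambda$. We need only the following properties of this vector space.

\begin{theorem}[\cite{V} for (i)--(iii), \cite{MSV} for (iv)]\label{SH}\leavevmode
\begin{enumerate}
\item[(i)] $SH_M(M)\cong QH$ and $SH_M(\emptyset)=0$.
\item[(ii)] $SH_M(\psi(K))\cong SH_M(K)$ for every symplectomorphism $\psi$ of $M$.
\item[(iii)] Let $K$ and $K'$ be preimages of closed sets under one smooth map from $M$ to a circle. (Any such map is involutive in the sense of \cite{V}.) Then there is an exact triangle with terms $SH_M(K\cup K')$, $SH_M(K)\oplus SH_M(K')$ and $SH_M(K\cap K')$.
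\item[(iv)] $K$ is heavy if and only if $SH_M(K)\ne0$.
\end{enumerate}
\end{theorem}

\section{Boundary depth}\label{BD}

\subsection{A max inequality}
For Hamiltonians with disjoint supports, Humili\`ere, Le Roux and Seyfaddini \cite{HLS}, Ganor and Tanny \cite{GT}, and Tanny \cite{Ta} bound the spectral invariant of a sum by the maximum of those of the summands, under hypotheses on $M$ and on the supports. We need a version with a background Hamiltonian, whose boundary depth appears as the error term.

\begin{lemma}\label{max}
Let $u:M\to[0,1]$ and $g,p,q:[0,1]\to\R$ be smooth, where $p$ and $q$ are non-negative and have disjoint supports. Then for every non-zero $a\in QH$,
\[
c\big(a,(g+p+q)\circ u\big)\le\max\big\{c\big(a,(g+p)\circ u\big),\,c\big(a,(g+q)\circ u\big)\big\}+\beta(g\circ u).
\]
\end{lemma}

\begin{proof}
Put $P=p\circ u$, $Q=q\circ u$ and $F=g\circ u+\eta$, where $\eta$ is time-dependent. Since non-degeneracy is a generic condition, there are arbitrarily $C^1$-small $\eta$ for which $F$, $F+P$, $F+Q$ and $F+P+Q$ are all non-degenerate. Each of these four Hamiltonians is a function of $u$ plus $\eta$. Along any of their trajectories, the derivative of $u$ is therefore $\pm\{u,\eta_t\}$. For small $\eta$, the variation of $u$ in unit time is less than the distance between the supports of $p$ and $q$. Hence Theorem \ref{square} applies.

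Let $s>\max\{c(a,F+P),c(a,F+Q)\}$. Choose $x\in HF(F+P)$ and $y\in HF(F+Q)$ which both map to $T^sa\in QH$. Their images in $HF(F)$ differ by an element of $\ker\iota_F$, which is annihilated by $T^{\beta(F)}$. By exactness, $(T^{\beta(F)}x,T^{\beta(F)}y)$ is the image of a class in $HF(F+P+Q)$. That class maps to $T^{s+\beta(F)}a$, so
\[
c(a,F+P+Q)\le s+\beta(F).
\]
Take the infimum over $s$, and then let $\eta\to0$.
\end{proof}

\subsection{Linked pairs}
Fix a real number $h>0$.

\begin{dfn}\label{linkdef}
Two disjoint compact sets $K_0,K_1\subset M$ are \emph{$h$-linked} if the following holds for every $\eps>0$. There are a class $a\in QH$ and smooth functions $S_0,S_1:M\to[0,h]$, with $S_i$ supported in $K_i$, such that
\[
c(a,0)=0,\qquad c(a,-S_0)\le-h+\eps,\qquad c(a,-S_1)\le-h+\eps .
\]
\end{dfn}

In other words, one class can be represented at the bottom of a well of depth $h$ in either set. The next proof shows that the same is then true of any level set lying between them.

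\begin{prop}\label{depth}
Let $K_0$ and $K_1$ be $h$-linked, and let $u:M\to[0,1]$ be smooth with $u|_{K_0}=0$ and $u|_{K_1}=1$. Let $g:[0,1]\to\R$ be smooth, and suppose there are $0<t_-<t_0<t_+<1$ with $g(t_-)=g(t_+)=\min g$ and $g(t_0)=\max g$. Then
\[
\beta(g\circ u)\ge\min\{h,\ \max g-\min g\}.
\]
\end{prop}

\begin{proof}
Fix $\eps>0$, and take $a$, $S_0$ and $S_1$ as in Definition \ref{linkdef}. We first claim that for smooth $v:[0,1]\to\R$,
\begin{equation}\label{level}
v\le h\ \text{ and }\ v(t)\le0\text{ for some }t\in(0,1)\quad\Longrightarrow\quad c(a,v\circ u)\le\eps .
\end{equation}
Given $\delta>0$, choose smooth $p,q:[0,1]\to[0,h]$, supported in $(t,1]$ and $[0,t)$ respectively, such that $p+q=h$ outside a neighborhood of $t$ on which $v\le\delta$. Then $v\le p+q+\delta$. Since $p\circ u$ vanishes on $K_0$, we have $p\circ u\le h-S_0$, and (F2) gives $c(a,p\circ u)\le\eps$. In the same way $q\circ u\le h-S_1$, so $c(a,q\circ u)\le\eps$. Lemma \ref{max} with zero background now gives
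\[
c(a,v\circ u)\le c\big(a,(p+q)\circ u\big)+\delta\le\eps+\beta(0)+\delta=\eps+\delta .
\]
Letting $\delta\to0$ proves \eqref{level}.

Adding a constant to $g$ does not change $\beta(g\circ u)$, so assume $\min g=0$. Put $d=\max g$ and $e=\max\{0,d-h\}$. Given $\delta>0$, multiply $d-g$ by cutoff functions supported on either side of $t_0$. Since $g(t_0)=d$, this produces new functions $p,q\ge0$, supported in $(t_0,1]$ and $[0,t_0)$ respectively, with
\[
d-\delta\le g+p+q\le d .
\]
The function $g+p-e$ is at most $h$ and is non-positive at $t_-$. The function $g+q-e$ is at most $h$ and is non-positive at $t_+$. By \eqref{level}, both $c(a,(g+p)\circ u)$ and $c(a,(g+q)\circ u)$ are at most $e+\eps$. Using $c(a,0)=0$, (F2) and Lemma \ref{max}, we obtain
\[
d-\delta\le c\big(a,(g+p+q)\circ u\big)\le e+\eps+\beta(g\circ u).
\]
Since $\delta$ and $\eps$ are arbitrary, $\beta(g\circ u)\ge d-e=\min\{h,d\}$.
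\end{proof}

To produce linked pairs we use a quantitative form of heaviness.

\begin{dfn}
An open set $U\subset M$ is \emph{$h$-heavy} if for every $\eps>0$ there is a smooth $S:M\to[0,h]$, supported in $U$, with $c(1,S)>h-\eps$.
\end{dfn}

\begin{lemma}\label{link}\leavevmode
\begin{enumerate}
\item[(1)] If $U$ is $h$-heavy and $\psi\in Ham(M,\omega)$ satisfies $\psi(\overline U)\cap\overline U=\emptyset$, then $\overline U$ and $\psi(\overline U)$ are $h$-linked.
\item[(2)] Let $U_0,\dots,U_{b(M)}$ be $h$-heavy open sets with pairwise disjoint closures. Then for some $j$, the sets $\overline{U_j}$ and $\bigcup_{i\ne j}\overline{U_i}$ are $h$-linked.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $c(1,S)>h-\eps$. By (F3), there is a class $a'$ with $\nu(a')\le0$ and $c(a',-S)<-h+\eps$. By (F1), the class $a=T^{-\nu(a')}a'$ satisfies
\begin{equation}\label{well}
c(a,0)=0,\qquad c(a,-S)<-h+\eps .
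\end{equation}
Part (1) now follows from (F2), with $S_0=S$ and $S_1=S\circ\psi^{-1}$.

For (2), fix $\eps$ and choose for each $U_i$ a pair $(a_i,S_i)$ satisfying \eqref{well}. There are more classes $a_i$ than $\dim_\Lambda QH$, so they satisfy a non-trivial linear relation. Dividing it by a coefficient of least valuation gives, for some $j$,
\[
a_j=\sum_{i\ne j}\kappa_ia_i\qquad\text{with all }\nu(\kappa_i)\ge0 .
\]
The function $S'=\sum_{i\ne j}S_i$ takes values in $[0,h]$ and is supported in $\bigcup_{i\neq j}U_i$. By (F1) and (F2),
\[
c(a_j,-S')\le\max_{i\ne j}c(a_i,-S')\le\max_{i\ne j}c(a_i,-S_i)<-h+\eps .
\]
Thus $a_j$, $S_j$ and $S'$ satisfy the conditions of Definition \ref{linkdef} for this $\eps$. Some index $j$ occurs for arbitrarily small $\eps$, and it is the index we seek.
\end{proof}

\section{Radially symmetric Hamiltonians}\label{RS}

Identify an embedded ball with $B(A)$, and put $\rho=\pi|z|^2$. The Hamiltonian $f(\rho)$ rotates each sphere $\{\rho=\text{const}\}$ along its Hopf circles, making $f'(\rho)$ turns in unit time.

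\begin{lemma}\label{ball}
If $h<w/2$, then $M$ contains an $h$-heavy open set whose closure is displaced by a Hamiltonian diffeomorphism.
\end{lemma}

\begin{proof}
Choose $r>h$ and an embedded ball $B(A)$ with $2r<A$. Fix $0<\delta<A-2r$. There is an area-preserving embedding $\sigma$ of the closed disk of area $r$ into the open upper half-plane with $\pi|\sigma(z)|^2\le2\pi|z|^2+\delta$. This is the standard construction that sends concentric circles to nested curves approximating the boundaries of half-disks; see \cite[Section 3.1]{Sc}. The map $\sigma\times\mathrm{id}$ embeds $B(r)$ in
\[
\{\rho\le2r+\delta,\ \operatorname{Im}z_1>0\}\subset\operatorname{int}B(A).
\]
This set is displaced by $z\mapsto-z$, and hence by the time-one map of $\rho/2$ cut off near $\partial B(A)$.

Now work in the coordinates of the smaller ball $B(r)$. Take $S=f(\rho)$, extended by zero, where $f=h$ near $0$, $f=0$ near $r$, and $-1<f'\le0$. All non-constant closed orbits of $S$ have period greater than one, so $c(1,S)=h$ by (F4). The interior of the smaller ball is therefore $h$-heavy.
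\end{proof}

The next lemma is needed only for the larger constants in cases (b) and (c) of Theorem \ref{main}.

\begin{lemma}\label{shell}
Let $M$ be $\lambda$-monotone and contain $B(A)$. If $\lambda>0$, assume also that $2A\le\gamma$. Then the shell $U=\{r_1<\rho<r_2\}$ is $h$-heavy whenever $h<r_1<r_2\le A$.
\end{lemma}

\begin{proof}
\textbf{The case $\lambda\le0$.} Choose $f:[0,A]\to[0,h]$ supported in $(r_1,r_2)$, with maximum $h$ and with no critical values other than $0$ and $h$. Let $S=f(\rho)$, extended by zero. We show that $c(1,tS)=th$ for all $t\in(0,1]$.

For a non-degenerate Hamiltonian, the spectral invariant of the unit is the action of a capped orbit of Conley--Zehnder index $n$. The mean index differs from this index by at most $n$ \cite{SZ}. Passing to a limit, $c(1,tS)$ is the action of a capped orbit of $tS$ with mean index $\Delta\in[0,2n]$.

An orbit with $tf'(\rho)=l\in\Z$, capped inside the ball, has action $tf(\rho)-l\rho$ and mean index $-2ln$; compare \cite[Section 4]{St}. Recapping changes the mean index by an even integer, and changes the action by $\lambda/2$ times that integer. With a capping of mean index $\Delta\in[0,2n]$, the action is therefore
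\[
tf(\rho)-l(\rho-n\lambda)+\tfrac{\lambda}{2}\Delta,\qquad\text{where }\tfrac\lambda2\Delta\in\{0,\lambda,\dots,n\lambda\}.
\]
For $l\ge1$ this is at most $h-\rho<0$, and for $l\le-1$ it is at least $\rho>h$. Since $0\le c(1,tS)\le th$, the orbit must be constant. The value of $tS$ at a constant orbit is $0$ or $th$, so
\[
c(1,tS)\in\{0\}\cup\{th+j\lambda:j=0,\dots,n\}.
\]
By continuity, the set of $t\in(0,1]$ with $c(1,tS)=th$ is open and closed. It contains all small $t$ by (F4), and so it contains $t=1$.

\textbf{The case $\lambda>0$.} Here we use Stevenson's barcode computation. Fix $r\in(r_1,r_2)$, so that $2r\le\gamma$. Applied to the ball $B(r)$ and the sequence $(1,0,0,\dots)$, \cite[Lemma 5.2]{St} gives the following: for every $\eps>0$ there is a smooth $F:M\to[0,r]$, supported in $\{r-\eps\le\rho\le r\}$, with $\beta(F)>r-\eps$.

Since $c(1,-F)\le0$, property (F6) gives $c(1,F)>r-\eps$. The function $S=(h/r)F$ takes values in $[0,h]$ and is supported in $U$ for small $\eps$. It satisfies $S\ge F-(r-h)$, so $c(1,S)>h-\eps$.
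\end{proof}

\section{Proof of the main theorem}\label{MP}

Extend each $f\in\E$ by zero to $\R$, and define $\hat f\in\E$ by
\[
\hat f(t)=\frac12\sum_{j=0}^3(-1)^jf(4t-j).
\]
For a smooth function $u:M\to[0,1]$, set
\[
\Phi_u(f)=\phi_{\hat f\circ u}.
\]
The map $f\mapsto\hat f$ is linear, and any two functions of $u$ Poisson commute. Hence $\Phi_u:\E\to Ham(M,\omega)$ is a homomorphism, and $d_H(\Phi_u(f),\Phi_u(g))=\|\Phi_u(g-f)\|_H$. The four summands of $\hat f$ have disjoint supports, so $\max\hat f=-\min\hat f=\frac12\|f\|_\infty$. Therefore
\begin{equation}\label{upper}
\|\Phi_u(f)\|_H\le\|f\|_\infty .
\end{equation}

\begin{prop}\label{lower}
Let $K_0$ and $K_1$ be $h$-linked, and suppose that $u|_{K_0}=0$ and $u|_{K_1}=1$. Then $\|\Phi_u(f)\|_H\ge\min\{h,\|f\|_\infty\}$ for all $f\in\E$.
\end{prop}

\begin{proof}
Choose $t\in(0,1)$ with $|f(t)|=\|f\|_\infty$. At the four points $(t+j)/4$, $j=0,\dots,3$, the function $\hat f$ alternates between its maximum and its minimum. Three consecutive ones among them are thus a minimum, a maximum and a minimum. By (F5) and Proposition \ref{depth},
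\[
\|\Phi_u(f)\|_H\ge\beta(\hat f\circ u)\ge\min\{h,\|f\|_\infty\}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A function $u$ as in Proposition \ref{lower} exists for any two disjoint compact sets. In view of \eqref{upper}, it suffices to find an $h$-linked pair.

In case (a), such a pair is provided by Lemma \ref{ball} and Lemma \ref{link}(1). In cases (b) and (c), choose an embedded ball $B(A)$ with $A>h$, and with $2A\le\gamma$ in case (c). Inside $\{h<\rho<A\}$, choose $b(M)+1$ concentric shells with disjoint closures. They are $h$-heavy by Lemma \ref{shell}, and Lemma \ref{link}(2) provides the pair.
\end{proof}

\begin{remark}
On $S^2$ the boundary depth never exceeds half the area \cite{KS}. The fraction $1/2$ in case (a) is therefore the best that the boundary depth can give for all manifolds at once.
\end{remark}

\section{Adaptation: Isometric embeddings of $C_c^\infty((0,1))$}\label{AD}

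We equip every cover of $M$ with the pulled-back symplectic form.

\begin{proof}[Proof of Theorem \ref{heavy}]
Let $\Pi:M'\to M$ be the cover, and let $X_0,\dots,X_{b(M')}$ be the given compact sets. Choose open neighborhoods $U_i\supset X_i$ with pairwise disjoint closures, and put $U_i'=\Pi^{-1}(U_i)$.

Each $U_i'$ is $h$-heavy in $M'$ for every $h$. Indeed, if $S:M'\to[0,h]$ is supported in $U_i'$ and equals $h$ on the heavy set $\Pi^{-1}(X_i)$, then $c(1,S)\ge h$. Apply Lemma \ref{link}(2) in $M'$ for $h=1,2,\dots$. Some index $j$ occurs infinitely often, so $\overline{U_j'}$ and $\bigcup_{i\ne j}\overline{U_i'}$ are $h$-linked for arbitrarily large $h$.

Choose a smooth $u:M\to[0,1]$ equal to $0$ on $\overline{U_j}$ and to $1$ on the other $\overline{U_i}$. Proposition \ref{lower}, applied in $M'$, gives
\begin{equation}\label{upstairs}
\|\Phi_{u\circ\Pi}(f)\|_H\ge\|f\|_\infty\qquad\text{for all }f\in\E .
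\end{equation}

Now let $G$ be any Hamiltonian on $M$ with $\phi_G=\Phi_u(f)$. Both $\phi_{G\circ\Pi}$ and $\Phi_{u\circ\Pi}(f)$ are lifts of $\Phi_u(f)$, so they differ by a deck transformation. This deck transformation is Hamiltonian, and so has a fixed point because Floer homology is non-zero. Since $M'$ is connected, it is the identity. Thus $G\circ\Pi$ generates $\Phi_{u\circ\Pi}(f)$, and \eqref{upstairs} gives
\[
\int_0^1\Big(\max_MG_t-\min_MG_t\Big)\,dt\ge\|f\|_\infty .
\]
Together with \eqref{upper}, this shows that $\|\Phi_u(f)\|_H=\|f\|_\infty$.
\end{proof}

It remains to find the heavy sets. Let $N$ be a closed connected symplectic manifold, and let $\theta:N\to\R/\Z$ be a smooth map which is surjective on $\pi_1$. For $k\ge2$, consider the connected cyclic cover
\[
N_k=\{(x,y)\in N\times\R/k\Z:\ \theta(x)\equiv y \bmod 1\}.
\]
It carries the circle-valued function $\theta_k(x,y)=y$ and the symplectomorphism $D(x,y)=(x,y+1)$.

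\begin{lemma}\label{betti}
If $k$ is a sufficiently large prime, then $k$ does not divide $b(N_k)$.
\end{lemma}

\begin{proof}
Let $N_\infty$ be the infinite cyclic cover determined by $\theta$, and lift a finite cell structure from $N$. The rational cellular chain complex $C$ of $N_\infty$ is a finitely generated free complex over the principal ideal domain $\mathcal R=\Q[\tau,\tau^{-1}]$. It therefore splits into $m$ copies of $\mathcal R$ with zero differential and finitely many two-term complexes $\mathcal R\xrightarrow{p_i}\mathcal R$ with $p_i\ne0$. Let $\ell$ be the number of indices $i$ with $p_i(1)=0$. Since $N_\infty$ is connected, $H_0(C)=\mathcal R/(\tau-1)$, and so $\ell\ge1$.

The chain complex of $N_k$ is $C\otimes_{\mathcal R}\mathcal R/(\tau^k-1)$. Hence
\[
b(N_k)=km+2\sum_i\dim_\Q\mathcal R/(p_i,\tau^k-1).
\]
For prime $k$ the polynomial $(\tau^k-1)/(\tau-1)$ is irreducible, and for large $k$ it divides none of the $p_i$. In that case $b(N_k)=km+2\ell$, which is not divisible by $k$ once $k>2\ell$.
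\end{proof}

\begin{prop}\label{levels}
If $k$ does not divide $b(N_k)$, then every level set of $\theta_k$ is heavy in $N_k$.
\end{prop}

\begin{proof}
Write $SH$ for $SH_{N_k}$. Fix $s\in\R$, and for $j=0,\dots,k-1$ put
\[
Z_j=\theta_k^{-1}(s+j),\qquad W_j=\theta_k^{-1}\big([s+j,s+j+1]\big).
\]
Then $Z_j=D^j(Z_0)$ and $W_j=D^j(W_0)$. We use the four parts of Theorem \ref{SH}.

Suppose that $Z_0$ is not heavy. By (iv) and (ii), $SH(Z_j)=0$ for all $j$. By (i) and (iii), $SH$ also vanishes on the disjoint union $Z_{k-1}\cup Z_0$. The intersection of $W_0\cup\dots\cup W_{j-1}$ with $W_j$ is $Z_j$ for $1\le j\le k-2$, and it is $Z_{k-1}\cup Z_0$ for $j=k-1$. Applying (iii) repeatedly, we find
\[
SH(N_k)\cong\bigoplus_{j=0}^{k-1}SH(W_j).
\]
By (ii) the summands are mutually isomorphic, and by (i) the left side has dimension $b(N_k)$. So $k$ divides $b(N_k)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
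If $b_1(M)>0$, take a regular fiber of a map $M\to\R/\Z$ representing a non-zero class in $H^1(M;\Z)$. One of its components is homologically non-trivial, and hence non-separating. So it suffices to prove the more general statement.

Let $\Sigma\subset M$ be a closed cooriented hypersurface, let $N\to M$ be a connected finite cover, and let $\Sigma'$ be a non-separating component of the preimage of $\Sigma$. A collar $\Sigma\times[0,1]\subset M$ lifts to a collar $\Sigma'\times[0,1]\subset N$. Choose a smooth non-decreasing $\chi:[0,1]\to[0,1]$ which equals $0$ near $0$, equals $1$ near $1$, and satisfies $\chi(s)=s$ on $[\frac14,\frac34]$. Define $\theta:N\to\R/\Z$ by $\theta(x,s)=\chi(s)$ on $\Sigma'\times[0,1]$ and $\theta=0$ elsewhere. Since $\Sigma'$ does not separate $N$, some loop crosses the collar exactly once, so $\theta$ is surjective on $\pi_1$.

Fix a prime $k$ as in Lemma \ref{betti}. Then $M'=N_k$ is a connected finite cover of $M$. For $s\in(\frac14,\frac34)$, the preimage of $\Sigma\times\{s\}$ in $M'$ contains $\theta_k^{-1}(s)$, and so is heavy by Proposition \ref{levels}. The sets $\Sigma\times\{s\}$ are compact, pairwise disjoint and infinite in number. Theorem \ref{heavy} completes the proof.
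\end{proof}

\end{document}
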